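\documentclass[11pt]{article}

\usepackage[a4paper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}[1]{\,\mathrm d#1}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\indic}{\mathbf 1}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

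\title{Polynomial relaxation of near-critical $\varphi^4_2$ and $\varphi^4_3$\\
via a sliding argument}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\vspace{-3em}

\begin{abstract}
We prove that the relaxation time of the Langevin dynamics of the continuum
$\varphi^4_2$ and $\varphi^4_3$ models is bounded by a fixed power of the
susceptibility. The bound holds for every coupling constant, throughout the
high-temperature phase, and uniformly in large volumes. Thus critical slowing
down in these models is polynomial: their dynamical critical exponent is
finite. No information on the static exponents is assumed. The proof takes its
static estimates from the Ding--Song--Sun inequality. Its dynamical input is
translation invariance, which lets a supersolution of the dynamics slide
through space at a small cost.
\end{abstract}

\section{Introduction and main result}

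Bauerschmidt and Dagallier \cite{BD24a} used the correlation inequality of
Ding, Song and Sun \cite{DSS23} to show that the continuum $\varphi^4_2$ and
$\varphi^4_3$ measures satisfy a log-Sobolev inequality whenever their
susceptibility $\chi$ is finite. The relaxation time $\tau$ of the Langevin
dynamics is at least $\chi$, and it is expected to diverge like a power of
$\chi$ at the critical point. The upper bound of \cite{BD24a} is instead
exponential in the integral of $\chi$ over the mass parameter. This is
polynomial when $\chi$ diverges at the mean-field rate, but a faster divergence
is expected in two and three dimensions. We prove that, in both dimensions,
\[
 \chi\leq\tau\leq C(1+\chi)^b
\]
throughout the high-temperature phase, with an absolute exponent $b$.

The argument exploits the monotonicity of the dynamics. An external field that
vanishes in a box and grows outside it, which we call a valley, defines a
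stationary supersolution. In the continuum, translations are generated by a
velocity field. We show that the valley can therefore be moved slowly, with a
small error. Hence equilibrium in one box spreads to the surrounding region in
polynomial time. This lets us lower a constant external field to zero in
polynomially many small steps. A finite-size criterion then gives the spectral
gap.

\paragraph{Related work.}
Polynomial bounds on critical relaxation were proved for the planar Ising model
by Lubetzky and Sly \cite{LS12}, using crossing estimates. They are also known
for hierarchical models \cite{BB20}, and for Ising models obeying the mean-field
bound on $\chi$, as in dimensions $d\geq5$ \cite{BD24b}. The Ding--Song--Sun
inequality was extended to the potentials of Ellis, Monroe and Newman
\cite{EMN76} by Abdelghani, Bauerschmidt, Bodineau and Dagallier \cite{ABBD26}
and by Ho \cite{Ho26}, and we work in that class.

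Several ideas below are borrowed. The smoothing of the measure and
Lemma~\ref{lem:lsi} come from the Polchinski flow and Eldan's stochastic
localization \cite{BD24a,BBD24,CE22}. Finite-size criteria for monotone dynamics
appear in the work of Martinelli and Olivieri \cite{MO94}. Martinelli and
Toninelli \cite{MT10} steer a monotone dynamics through a sequence of
equilibrium measures, and Ganguly and Gheissari \cite{GG26} combine this with
warm starts. The comparison with translates is modeled on the sliding method for
elliptic equations \cite{BN91}.

\subsection{Setting and statement}

Let $d\in\{2,3\}$ and $\Lambda=\eps\Z^d/L\Z^d$, where $\eps\leq1\leq L$ and
$L/\eps$ is an even integer. Write $\abs{x}$ for the sup-distance from $x$ to
$0$ on the torus. We use the continuum normalization
\[
 \int u=\eps^d\sum_{x\in\Lambda}u_x,\qquad (u,v)=\int uv,\qquad
 \norm{u}^2=(u,u),\qquad
 \nabla_xF=\eps^{-d}\frac{\partial F}{\partial\varphi_x}.
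\]
Kernels, convolutions, white noise and Brownian motion on $\R^\Lambda$ refer to
this inner product. With
$(\Delta\varphi)_x=\eps^{-2}\sum_{y\sim x}(\varphi_y-\varphi_x)$, define
\begin{equation}
\label{eq:gibbs}
 \nu(\mathrm d\varphi)\propto
 \exp\Bigl\{-\frac12(\varphi,-\Delta\varphi)-\int V(\varphi)\Bigr\}\dd{\varphi}.
\end{equation}
The relaxation time $\tau$ is the smallest constant such that
$\Var_\nu(F)\leq\tau\,\nu(\norm{\nabla F}^2)$ for all smooth $F$. It is the
inverse spectral gap of the Langevin dynamics
$\mathrm d\varphi=(\Delta\varphi-V'(\varphi))\dd{s}+\sqrt2\dd{B}$.
For $s\geq0$, let $\chi_s$ be the susceptibility
$\int\nu(\varphi_0\varphi_x)\dd{x}$ of the model with potential $V(r)+sr^2/2$.

\begin{definition}
\label{def:class}
The model \eqref{eq:gibbs} is \emph{admissible} if $V\in C^2(\R)$ is even, $V'$
is convex on $[0,\infty)$, $V(r)/r^2\to\infty$ as $r\to\infty$, and
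\begin{equation}
\label{eq:uv}
 \chi_1\leq\frac{11}{10},\qquad
 \int_1^\infty\Bigl(\chi_s-\frac1s\Bigr)_+\dd{s}\leq1.
\end{equation}
\end{definition}

For the massless free field, $\chi_s=1/s$. Condition \eqref{eq:uv} thus concerns
only distances below the unit length, and it allows $\chi_0$ to be arbitrarily
large.

\begin{theorem}[Polynomial relaxation]
\label{thm:main}
There is an absolute constant $b$ with the following property. Suppose that the
model is admissible, and let $\chi\geq\max\{2,\chi_0\}$. If $L\geq\chi^b$ and
$\eps\leq L^{-d-1}$, then $\tau\leq\chi^b$.
\end{theorem}

The $\varphi^4_d$ model with coupling $\lambda>0$ and mass parameter $\mu\in\R$
has the potential
\[
 V(r)=\frac\lambda4r^4+\frac{\mu+a^\eps}2r^2,\qquad
 a^\eps=-3\lambda\,\mathcal C(0)+6\lambda^2\int\mathcal C^3,\qquad
 \mathcal C=(1-\Delta)^{-1}(0,\cdot),
\]
as in \cite{BD24a}. Denote its susceptibility and relaxation time by
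$\chi^{\eps,L}(\mu)$ and $\tau^{\eps,L}(\mu)$. Define $\chi(\mu)$ and
$\tau(\mu)$ by applying $\limsup_{L\to\infty}\limsup_{\eps\to0}$ to these
quantities.

\begin{corollary}[The $\varphi^4_2$ and $\varphi^4_3$ models]
\label{cor:phi4}
For every $\lambda>0$ and $\mu_0\in\R$ there is $C_0<\infty$ such that, for all
$\mu\geq\mu_0$,
\begin{equation}
\label{eq:phi4}
 \chi(\mu)\leq\tau(\mu)\leq C_0\bigl(1+\chi(\mu)\bigr)^b.
\end{equation}
The same inequalities hold for $\chi^{\eps,L}(\mu)$ and $\tau^{\eps,L}(\mu)$
whenever $L\geq C_0(1+\chi^{\eps,L}(\mu))^b$ and $\eps\leq L^{-d-2}$.
\end{corollary}

\begin{proof}
The test function $\int\varphi$ gives the lower bound. By
\cite[Proposition~4.1]{BD24a}, there is a function $\varrho\geq0$, independent
of $\eps$ and $L$ and integrable at infinity, such that
$\chi^{\eps,L}(\mu_0+s)\leq1/s+\varrho(s)$ for all $s\geq s_0(\lambda,\mu_0)$.
By Griffiths' inequality the susceptibility decreases in the mass, so the same
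bound holds for every $\mu\geq\mu_0$. Choose $t\geq\max\{1,2s_0\}$ with
$\int_{9t/10}^\infty\varrho\leq10^{-3}$. Then
\[
 t\chi^{\eps,L}(\mu+t)\leq10\int_{9t/10}^t\chi^{\eps,L}(\mu+s)\dd{s}
 \leq\frac{11}{10}.
\]
The field $t^{-(d-2)/4}\varphi(\cdot/\sqrt t)$ has a law of the form
\eqref{eq:gibbs}, with spacing $\eps\sqrt t$ and side $L\sqrt t$. Its relaxation
time is $t\tau^{\eps,L}(\mu)$, and $\chi_s=t\chi^{\eps,L}(\mu+ts)$. It is
therefore admissible. Apply Theorem~\ref{thm:main} with
$\chi=2+t\chi^{\eps,L}(\mu)$.
\end{proof}

The critical mass $\mu_c(\lambda)$ is finite \cite[Section~1]{BD24a}, so we may
take $\mu_0=\mu_c(\lambda)$. The Poincar\'e inequality for smooth cylinder
functions passes to weak limits. Hence it holds, with the constant in
\eqref{eq:phi4}, for the limiting fields on $\R^d$.

\begin{remark}
The exponent $b$ given by the proof is very large. We bound the spectral gap
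only; a polynomial bound on the log-Sobolev constant is not proved here. The
smallness of $\eps$ is needed because translations must be nearly continuous.
In particular, the theorem does not cover the approach to criticality on a fixed
lattice.
\end{remark}

\section{Static estimates and the smoothed dynamics}

From now on the hypotheses of Theorem~\ref{thm:main} are in force. The letter
$C$ denotes absolute constants, and $C_p$ may also depend on $p$. We write
$\norm{\cdot}_p$ for the $L^p$ norm of a random variable. Inequalities between
fields or kernels are pointwise.

For $U\colon\Lambda\to[0,\infty)$ and $g\in\R^\Lambda$, let
\[
 \nu_{U,g}(\mathrm d\varphi)\propto
 e^{-(\varphi,U\varphi)/2+(g,\varphi)}\,\nu(\mathrm d\varphi),\qquad
 G_U(x,y)=\nu_{U,0}(\varphi_x\varphi_y).
\]
For constant $U=s$ we write $G_s(x,y)=G_s(x-y)$, so that $\int G_s=\chi_s$. Put
$G=G_0$. The FKG and Ding--Song--Sun inequalities, in the form proved in
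\cite{Ho26}, and Griffiths' inequality give
\begin{equation}
\label{eq:dss}
 0\leq\Cov_{\nu_{U,g}}(\varphi_x,\varphi_y)\leq G_U(x,y)\leq G(x-y)
 \qquad\text{for every }g\in\R^\Lambda.
\end{equation}
Let $\omega(p)$ be the Fourier symbol of $-\Delta$. The infrared bound
\cite{FSS76} gives
\begin{equation}
\label{eq:infrared}
 0\leq\widehat G_1(p)\leq\min\{\chi_1,1/\omega(p)\}.
\end{equation}
Since $d\leq3$, the Hausdorff--Young inequality then yields $\norm{G_1}\leq C$
and $\int G_1^{5/2}\leq C$.

\begin{lemma}
\label{lem:decay}
There is $\xi\leq C\chi^2$ such that
\[
 \int G_1(x)e^{\abs{x}/10}\dd{x}\leq4d,\qquad
 \int G(x)e^{\abs{x}/\xi}\dd{x}\leq6\chi,\qquad
 \norm{G}\leq C\chi.
\]
\end{lemma}

\begin{proof}
We first prove a version of Simon's inequality \cite{Sim80}: for $U\leq U'$,
\begin{equation}
\label{eq:simon}
 G_U(x,y)\leq G_{U'}(x,y)+\int G_{U'}(x,z)(U'-U)(z)G_U(z,y)\dd{z}.
\end{equation}
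Let $\varphi\sim\nu_{U,0}$, let $\zeta$ be an independent white noise, and put
$Y=(U'-U)\varphi+\sqrt{U'-U}\,\zeta$. Given $Y$, the law of $\varphi$ is
$\nu_{U',Y}$. By \eqref{eq:dss} and the law of total covariance,
\[
 G_U(x,y)\leq G_{U'}(x,y)+\Cov(f(\varphi),\varphi_y),\qquad
 f(\varphi)=\E\bigl[\nu_{U',Y}(\varphi_x)\mid\varphi\bigr].
\]
Again by \eqref{eq:dss}, the function
$\int G_{U'}(x,z)(U'-U)(z)\varphi_z\dd{z}-f(\varphi)$ is increasing. The FKG
inequality now gives \eqref{eq:simon}. In particular $G\leq G_1+G_1*G$, which
proves the third claim.

For the first claim, let $N_s=\int G_s(x)\cosh(x_1/10)\dd{x}$, with
$\abs{x_1}\leq L/2$. By \eqref{eq:simon}, the kernel
$\Gamma_s=\partial_sG_s+G_s*G_s$ is nonnegative. Since $G_s$ is even in $x_1$,
we have $\int(G_s*G_s)\cosh(x_1/10)\leq N_s^2$. Therefore
\[
 -N_s'\leq N_s^2-\int\Gamma_s=N_s^2-\chi_s^2-\chi_s'.
\]
For $y_s=s^2(N_s-\chi_s)\geq0$, this reads
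$-y_s'\leq y_s\bigl(2(\chi_s-1/s)+y_s/s^2\bigr)$. The function
$V(r)-V''(0)r^2/2$ increases in $\abs{r}$, so Griffiths' inequality gives
$G_s\leq(-\Delta+s+V''(0))^{-1}$ for large $s$. Expanding in $1/s$, we find
\[
 \limsup_{s\to\infty}y_s\leq2\eps^{-2}\bigl(\cosh(\eps/10)-1\bigr)\leq1/50.
\]
Integrate down from $s=\infty$. As long as $y\leq1$, condition \eqref{eq:uv}
gives $y_s\leq e^3/50<1/2$. This bound therefore persists down to $s=1$, and
$N_1\leq2$. The first claim follows from
$e^{\abs{x}/10}\leq2\sum_i\cosh(x_i/10)$.

For the second claim, choose $20\leq w\leq C\log\chi$ with
$4de(1+\chi)e^{-w/20}\leq1/8$, and put $\xi=9\chi w$. By the pigeonhole
principle, some $r\in[0,\xi-w]$ satisfies $\int_{r<\abs{z}\leq r+w}G\leq1/8$.
Let $U=\indic_{\{\abs{z}>r\}}$. By \eqref{eq:simon} with $U'=1$,
\[
 G_U(z,0)\leq G_1(z)+\int_{\abs{z'}\leq r}G_1(z-z')G(z')\dd{z'}.
\]
With the first claim, this gives
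$\int_{\abs{z}>r+w}G_U(0,z)e^{\abs{z}/\xi}\dd{z}\leq1/8$. Now apply
\eqref{eq:simon} to the pair $0\leq U$. For $N=\int Ge^{\abs{x}/\xi}$ we obtain
$N\leq e\chi+\frac18+\frac{e+1}8N$, and hence $N\leq6\chi$.
\end{proof}

We recall stochastic localization \cite{CE22,BBD24}. Write
$m_s(g)=\nu_{s,g}(\varphi)$. For $r\geq0$, let $Z$ solve
\begin{equation}
\label{eq:localization}
 \mathrm dZ_s=m_{r+s}(g+Z_s)\dd{s}+\mathrm dB'_s,\qquad Z_0=0,
\end{equation}
where $B'$ is a Brownian motion. Then $Z_s$ has the law of $s\varphi+B'_s$, with
$\varphi\sim\nu_{r,g}$ independent of $B'$. The measures
$\nu^s=\nu_{r+s,g+Z_s}$ form a martingale, with
$\mathrm d\nu^s(F)=(\Cov_{\nu^s}(F,\varphi),\mathrm dB'_s)$.

Say that a measure satisfies $\mathrm{LS}(A)$ if
$\Ent(F^2)\leq2A\,\E\norm{\nabla F}^2$ for all smooth $F$. This implies the
Poincar\'e inequality with constant $A$. The next lemma is essentially the bound
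of \cite{BD24a}; we include the short proof from \cite{CE22}.

\begin{lemma}
\label{lem:lsi}
The measure $\nu_{1,g}$ satisfies $\mathrm{LS}(e)$ for every $g$, and $\nu$
satisfies $\mathrm{LS}(e^{1+\chi})$.
\end{lemma}

\begin{proof}
By \eqref{eq:dss}, every linear tilt of $\nu^s$ has covariance operator at most
$\chi_{r+s}$. Thus linear functionals are sub-Gaussian, and the entropy
inequality gives
$\norm{\Cov_{\nu^s}(F^2,\varphi)}^2\leq2\chi_{r+s}\,\nu^s(F^2)\Ent_{\nu^s}(F^2)$.
By It\^o's formula,
\[
 \frac{\mathrm d}{\mathrm ds}\E\Ent_{\nu^s}(F^2)
 =-\frac12\E\frac{\norm{\Cov_{\nu^s}(F^2,\varphi)}^2}{\nu^s(F^2)}
 \geq-\chi_{r+s}\,\E\Ent_{\nu^s}(F^2).
\]
For large $s$, the Bakry--\'Emery criterion gives
$\mathrm{LS}(1/(r+s+V''(0)))$ for $\nu^s$. Integrate, let $s\to\infty$, and use
\eqref{eq:uv}, with $r=1$ and $r=0$.
\end{proof}

Let $\pi_g$ be the law of $Y=\varphi+g+\zeta$, where $\varphi\sim\nu_{0,g}$ and
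$\zeta$ is an independent white noise. Thus
\[
 \pi_g(\mathrm dY)\propto
 e^{-\norm{Y}^2/2+(g,Y)}\,\nu_{1,0}\bigl(e^{(Y,\varphi)}\bigr)\dd{Y}.
\]
Put $\pi=\pi_0$. As a convolution, $\pi$ satisfies $\mathrm{LS}(A)$ with
\begin{equation}
\label{eq:A}
 A=1+e^{1+\chi}.
\end{equation}
For every $g$, the covariance kernel of $\pi_g$ is nonnegative and at most
$\mathrm{id}+G$. Hence
\begin{equation}
\label{eq:subgaussian}
 \log\pi_g\bigl(e^{(u,Y-\pi_g(Y))}\bigr)\leq\chi\norm{u}^2
 \qquad(u\in\R^\Lambda).
\end{equation}
Write $m=m_1$. The measure $\pi_g$ is reversible for
\begin{equation}
\label{eq:sde}
 \mathrm dY_s=\bigl(m(Y_s)-Y_s+g\bigr)\dd{s}+\sqrt2\dd{B_s}.
\end{equation}
Let $P^g_s$ be the semigroup, $\mathcal L^g$ the generator, and $P_s=P^0_s$. By
\eqref{eq:dss}, the Jacobian $\Sigma(Y)$ of $m$ is a symmetric kernel with
$0\leq\Sigma\leq G_1$. Consequently $\pi_g$ satisfies the FKG inequality, and
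solutions of \eqref{eq:sde} are increasing in $Y_0$ and in $g$. Moreover,
\begin{equation}
\label{eq:jacobian}
 \nabla_yP_sF=\E\int J_s(x,y)\nabla_xF(Y_s)\dd{x},\qquad
 0\leq J_s(x,y)\leq\bar J_s(x-y),
\end{equation}
where $J_s$ is the Jacobian of the flow and
$\bar J_s=e^{-s}\sum_{n\geq0}s^nG_1^{*n}/n!$. We have $\int\bar J_s\leq e^{s/10}$
and $\int\bar J_se^{\abs{x}/10}\leq e^{4ds}$. Since $1-\Sigma\geq-1/10$ as an
operator, the reverse local Poincar\'e inequality \cite[Theorem~4.7.2]{BGL14}
gives
\begin{equation}
\label{eq:smoothing}
 \norm{\nabla P^g_1F}^2\leq P^g_1(F^2).
\end{equation}

Write $\rho\preceq_\eta\rho'$ if $\rho(F)\leq\rho'(F)+\eta$ for every continuous
increasing $F$ with values in $[0,1]$, and omit $\eta$ when it is zero. These
relations are preserved by $P^g_s$, and their errors add when they are chained.
For $g\leq g'$, monotonicity gives
\begin{equation}
\label{eq:supersolution}
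 \rho P^g_s\preceq\rho P^{g'}_s,\qquad \pi_{g'}P^g_s\preceq\pi_{g'}.
\end{equation}
By \eqref{eq:smoothing}, any coupling of $Y\sim\rho$ and $Y'\sim\rho'$ gives
\begin{equation}
\label{eq:almost-ordered}
 \rho P^g_1\preceq_\eta\rho'P^g_1,\qquad \eta=\E\min\{1,\norm{(Y-Y')_+}\}.
\end{equation}

\begin{lemma}
\label{lem:coupling}
There are stationary solutions $X^g$ of \eqref{eq:sde}, all driven by the same
Brownian motion, with the following properties. Let $g\leq g'$, $s\geq0$, and
$D=X^{g'}_s-X^g_s$. Then
\[
 D\geq g'-g,\qquad \E D\leq(g'-g)+G*(g'-g),\qquad
 \norm{D_x-\E D_x}_p\leq C_p\chi.
\]
If $Y$ solves \eqref{eq:sde} with field $g$, the same Brownian motion, and
$Y_0=X^{g'}_0$, then
\begin{equation}
\label{eq:drop}
 X^g_s\leq Y_s\leq X^{g'}_s-\tfrac12(g'-g)\qquad(s\geq1).
\end{equation}
\end{lemma}

\begin{proof}
Take $X^g_0=g+Z_1$, where $Z$ solves \eqref{eq:localization} with $r=0$ and with
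one $B'$ for all $g$, independent of $B$. Both $g+Z$ and $X^g$ increase in $g$.
Up to a Gaussian term that does not depend on $g$, the field $X^g_s$ equals
\[
 g+e^{-s}\int_0^1m_u(g+Z_u)\dd{u}+\int_0^se^{-(s-u)}m(X^g_u)\dd{u}.
\]
This proves $D\geq g'-g$. Each coordinate of $m_u(g+Z_u)$ is a martingale in $u$
with quadratic variation at most $\norm{G}^2\leq C\chi^2$ on $[0,1]$. Its value
at $u=1$ has the same law as that coordinate of $m(X^g_s)$. This proves the
moment bound. The bound on $\E D$ follows from \eqref{eq:dss}. Finally,
$X^{g'}_s-(1-e^{-s})(g'-g)$ is a supersolution of the equation with field $g$,
because $m$ is increasing. This proves \eqref{eq:drop}.
\end{proof}

\section{Translations and sliding supersolutions}

\subsection{A velocity field for translations}

Let $\partial^\eps_iu(x)=\eps^{-1}(u(x+\eps e_i)-u(x))$. Translating $g$
translates $\pi_g$. The obvious velocity field for this motion is
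$\partial^\eps_iY$, which diverges as $\eps\to0$. We replace it by one with
bounded moments.

\begin{lemma}
\label{lem:velocity}
Suppose that $\abs{\partial^\eps_ig}\leq2$. There is a map
$\mathcal V^i\colon\R^\Lambda\to\R^\Lambda$ such that
$\norm{\mathcal V^i_x}_p\leq C_p\chi$ under $\pi_g$ for all $x$ and $p$, and
\[
 \abs[\big]{\Cov_{\pi_g}\bigl(F,(\partial^\eps_ig,Y)\bigr)
 -\pi_g\bigl((\mathcal V^i,\nabla F)\bigr)}
 \leq C\eps\chi^2L^d\sup\abs{F}
\]
for every smooth bounded $F$ with bounded gradient.
\end{lemma}

\begin{proof}
Write $\partial=\partial^\eps_i$ and $K=e^{\Delta/10}$. Let $Y\sim\pi_g$ and
$\widetilde Y=KY+\zeta'$, where $\zeta'$ is an independent white noise.

\emph{Conditional convexity.}
Given $\widetilde Y$, the potential of $Y$ has Hessian
$\mathcal H=1-\Sigma+K^2$. Split $u=u_+-u_-$ and use $0\leq\Sigma\leq G_1$ to get
\[
 (u,\Sigma u)\leq(u_+,G_1*u_+)+(u_-,G_1*u_-)
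 =\tfrac12(u,G_1*u)+\tfrac12(\abs{u},G_1*\abs{u}).
\]
The last term is at most $\frac{11}{20}\norm{u}^2$. Hence $\mathcal H$ is
bounded below by the Fourier multiplier
$\frac9{20}-\frac12\widehat G_1+e^{-\omega/5}$. Using \eqref{eq:infrared}
separately for $\omega\leq5/2$ and $\omega\geq5/2$, we obtain
$\mathcal H\geq1/4$ as an operator.

\emph{The translation identity.}
The field $Y+\eps\partial Y$ is a translate of $Y$, so its law is
$\pi_{g+\eps\partial g}$. In particular
$\abs{\partial\pi_g(Y)}\leq2(1+\chi)$. The kernels of $K\partial$ and
$K^2\partial$ have $L^2$ norm at most $C$, by Plancherel's identity. Therefore
\eqref{eq:subgaussian} gives
\begin{equation}
\label{eq:KdY}
 \norm{(K\partial Y)_x}_p+\norm{(K^2\partial Y)_x}_p\leq C_p\chi.
\end{equation}
Assume $\abs{F}\leq1$, and put $\Phi(\widetilde Y)=\E[F(Y)\mid\widetilde Y]$, so
that $\nabla\Phi=K\Cov(Y,F\mid\widetilde Y)$. The two functions
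\[
 \theta\longmapsto\E\,\Phi(KY+\theta K\partial Y+\zeta'),\qquad
 \theta\longmapsto
 \frac{\E[e^{\theta(\partial g,Y)}\Phi(\widetilde Y)]}{\E\,e^{\theta(\partial g,Y)}}
\]
agree at $\theta=0$ and at $\theta=\eps$. Integration by parts in $\zeta'$
bounds the second derivative of the first by $2\E\norm{K\partial Y}^2$. The
second derivative of the other is a third cumulant, bounded by
$2(1+\chi)\norm{\partial g}^2$. Both bounds are at most $C\chi^2L^d$. Comparing
the first derivatives at zero, we get
\[
 \Cov\bigl(\Phi(\widetilde Y),(\partial g,Y)\bigr)
 =\E\bigl(K\partial Y,\nabla\Phi(\widetilde Y)\bigr)+O(\eps\chi^2L^d).
\]
The law of total covariance now gives
\begin{equation}
\label{eq:ward}
 \Cov\bigl(F,(\partial g,Y)\bigr)
 =\E\Cov\bigl(F,(\beta,Y)\mid\widetilde Y\bigr)+O(\eps\chi^2L^d),
\end{equation}
where $\beta=\partial g+\E[K^2\partial Y\mid\widetilde Y]$. By \eqref{eq:KdY},
$\norm{\beta_x}_p\leq C_p\chi$.

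\emph{Locality.}
Fix $\widetilde Y$, and let $(Y_s)$ be the stationary Langevin diffusion of the
conditional law. The Helffer--Sj\"ostrand representation \cite{HS94}, in
semigroup form, reads
\[
 \Cov\bigl(F,(\beta,Y)\mid\widetilde Y\bigr)
 =\int_0^\infty\E\bigl[(\nabla F(Y_0),u^s_s)\mid\widetilde Y\bigr]\dd{s}.
\]
Here $u=u^s$ solves $\dot u_r=-\mathcal H(Y_{s-r})u_r$ with $u_0=\beta$.

We bound $u$ by a Combes--Thomas argument. Fix $x$ and let
$w(y)=e^{-\kappa\abs{y-x}}$. The kernel of $\mathcal H-1$ is bounded in absolute
value by $\Theta=G_1+K^2(0,\cdot)$, and $\int\Theta e^{\abs{z}/10}$ and
$\int\Theta^{5/2}$ are at most $C$. For a small absolute $\kappa>0$, Schur's
test and H\"older's inequality therefore give
\[
 \norm{w\mathcal Hw^{-1}-\mathcal H}_{\mathrm{op}}
 \leq\int\Theta(z)\bigl(e^{\kappa\abs{z}}-1\bigr)\dd{z}\leq\frac18,\qquad
 \int\Theta(z)^2e^{2\kappa\abs{z}}\dd{z}\leq C.
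\]
The first bound and $\mathcal H\geq1/4$ imply
$\norm{wu_r}\leq e^{-r/8}\norm{w\beta}$. The second implies
$\abs{\dot u_r(x)+u_r(x)}\leq C\norm{wu_r}$. Hence
\[
 \abs{u^s_s(x)}\leq Ce^{-s/8}\bigl(\abs{\beta_x}+\norm{w\beta}\bigr).
\]
Define $\mathcal V^i(Y_0)=\int_0^\infty\E[u^s_s\mid Y_0]\dd{s}$, where
$\widetilde Y$ is now averaged as well. The moment bound follows from Jensen's
and Minkowski's inequalities, and \eqref{eq:ward} is the required estimate.
\end{proof}

\subsection{Sliding a valley}

Fix the parameters
\[
 W=\lceil\chi^{b_0}\rceil,\qquad T=W^{700},\qquad\delta=W^{-3}.
\]
Since $\chi\geq2$, we can choose the absolute constant $b_0$ so that
$W\geq\max\{\xi^3,\chi^2\}$ and so that $W$ exceeds any given absolute constant.
We use this freely. We take $b$ so large that $L\geq T$. Then also
$\eps L^d\leq1/T$.

Let $\psi$ be a mollification, at unit scale, of the $L$-periodic function equal
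to $(\abs{r}-W-1)_+$ on $[-L/2,L/2]$. The \emph{valley} is the function
$k(x)=\sum_i\psi(x_i)$ on the continuous torus. It satisfies
$0\leq k(x)\leq d\abs{x}$, $\abs{\partial_ik}\leq1$ and
$\abs{\partial_i^2k}\leq C$. Moreover,
\[
 k(x)=0\quad(\abs{x}\leq W),\qquad k(x)\geq\abs{x}/4\quad(\abs{x}\geq2W).
\]
For $a\in\R^d$, write $k_a=k(\cdot-a)$. From now on $h$ denotes a constant
field.

\begin{lemma}[Sliding]
\label{lem:sliding}
If $h\in\R$, $\abs{a-a'}\leq10W$ and $s\geq T$, then
\[
 \pi_{h+2k_a}P^h_s\preceq_\eta\pi_{h+2k_{a'}},\qquad\eta=W^8T^{-1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:supersolution} we may take $s=T$. Let $F$ be increasing with values
in $[0,1]$. By approximation, assume that it is smooth with bounded derivatives.
Let $a_r$ move from $a$ to $a'$ along a shortest segment, at constant speed, for
$0\leq r\leq T$. Put
\[
 g_r=h+2k_{a_r},\qquad F_r=P^h_{T-r}F,\qquad
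 \Psi(z)=z+\alpha z^2,\qquad\alpha=T^{-1/2}.
\]
We have $\dot g_r=-\sum_i\dot a_{r,i}\,\partial^\eps_ig_r+O(\eps W/T)$. With the
fields of Lemma~\ref{lem:velocity} for $g_r$, set
$v=-\sum_i\dot a_{r,i}\mathcal V^i$. Then $\norm{v_x}_p\leq C_pW^2/T$. Use that
lemma, the identity $\mathcal L^h=\mathcal L^{g_r}-(2k_{a_r},\nabla)$, and
integration by parts under $\pi_{g_r}$. This gives
\[
 \frac{\mathrm d}{\mathrm dr}\pi_{g_r}\bigl(\Psi(F_r)\bigr)
 =\pi_{g_r}\Bigl(2\alpha\norm{\nabla F_r}^2
 +\Psi'(F_r)\,(2k_{a_r}+v,\nabla F_r)\Bigr)+O(W^3T^{-2}).
\]
Since $\nabla F_r\geq0$, only the part of $v$ that exceeds the valley can make
this negative. Let $u=(\abs{v}-2k_{a_r})_+$. As $0\leq\Psi'\leq2$, the integrand
is at least
\[
 2\alpha\norm{\nabla F_r}^2-2\norm{u}\norm{\nabla F_r}
 \geq-\frac{\norm{u}^2}{2\alpha}.
\]
Use $u_x^2\leq v_x^2$ when $\abs{x-a_r}\leq2W$, and
$u_x^2\leq Cv_x^6\abs{x-a_r}^{-4}$ otherwise. Since $d\leq3$, we get
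$\pi_{g_r}(\norm{u}^2)\leq CW^7T^{-2}$, uniformly in $L$. Integration over $r$
yields
\[
 \pi_{g_0}(P^h_TF)\leq\pi_{g_0}\bigl(\Psi(F_0)\bigr)
 \leq\pi_{g_T}(F)+\alpha+\frac{CW^7}{\alpha T}+\frac{CW^3}T.\qedhere
\]
\end{proof}

\subsection{Lowering the external field}

Partition $\Lambda$ into boxes with side lengths in $[1,2]$, called cells. For a
cell $Q$, let $f_Q(Y)=\int_QY$. Lemma~\ref{lem:decay} and $W\geq\xi^3$ give
\begin{equation}
\label{eq:wall}
 \int_Q(k_z+G*k_z)\leq C\chi\xi e^{-W/(2\xi)}\leq e^{-2\sqrt W}\qquad(z\in Q).
\end{equation}
For any difference $D$ as in Lemma~\ref{lem:coupling}, the moment bound with
$p=40$ gives
\begin{equation}
\label{eq:fluctuation}
 \E\int\Bigl(D_x-\E D_x-\frac{W+\abs{x}}{32}\Bigr)_+^2\dd{x}
 \leq C\chi^{40}\int\frac{\mathrm dx}{(W+\abs{x})^{38}}\leq W^{-11}.
\end{equation}
The next lemma lowers the field by $\delta$, with an error much smaller than
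$\delta$.

\begin{lemma}
\label{lem:lowering}
For $0\leq h\leq W$, we have
$\pi_{h+\delta+k}P^h_{T+1}\preceq_{W^{-5}}\pi_{h+k}$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the union of the cells that meet $\{\abs{x}\leq2W\}$. Fix a cell
$Q\subset\Omega$, and put
\[
 F=\min\Bigl\{1,\Bigl(\frac12+\frac{f_Q}{2W^3}\Bigr)_+\Bigr\},\qquad
 c=\pi_h(F),\qquad\eta=W^9T^{-1/2}=W^{-341}.
\]
Slide the valley to a point of $Q$ by Lemma~\ref{lem:sliding}. Then use
Lemma~\ref{lem:coupling} and \eqref{eq:wall}. We obtain
\begin{equation}
\label{eq:spread}
 \pi_{h+2k_a}(P^h_sF)\leq c+\eta\qquad(\abs{a}\leq5W,\ s\geq T).
\end{equation}

We first show that $P^h_TF$ is nearly constant under $\pi_h$. Take $a=5We_1$, so
that $k_a\geq1$ on $Q$. For $0<\theta\leq1$, Taylor's formula and
\eqref{eq:spread} give
\[
 c+\theta\Cov_{\pi_h}(f_Q,P^h_{2T}F)-C\chi\theta^2
 \leq\pi_{h+\theta\indic_Q}(P^h_{2T}F)
 \leq\pi_{h+2k_a}(P^h_{2T}F)\leq c+\eta.
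\]
Choose $\theta=\sqrt\eta$. Since $f_Q-F$ is increasing, reversibility and the
FKG inequality give
\[
 \Var_{\pi_h}(P^h_TF)=\Cov_{\pi_h}(F,P^h_{2T}F)
 \leq\Cov_{\pi_h}(f_Q,P^h_{2T}F)\leq C\chi\sqrt\eta.
\]

Next we transfer this to $\pi_{h+\delta+k}$. The difference
$P^h_TF(X^{h+2k}_0)-P^h_TF(X^h_0)$ is nonnegative. Its mean is at most $\eta$,
by \eqref{eq:spread} with $a=0$. Hence
\[
 \pi_{h+2k}\bigl(\abs{P^h_TF-c}\bigr)\leq C\chi^{1/2}\eta^{1/4}.
\]
We have $h+\delta+k\leq h+2k+\delta\indic_\Omega$. By \eqref{eq:subgaussian},
the density of $\pi_{h+2k+\delta\indic_\Omega}$ with respect to $\pi_{h+2k}$ has
$L^2$ norm at most $\exp(C\chi\delta^2W^3)\leq2$. By the Cauchy--Schwarz
inequality,
\begin{equation}
\label{eq:warm}
 \pi_{h+\delta+k}(P^h_TF)\leq c+W\eta^{1/8}.
\end{equation}

Now let $Y$ solve \eqref{eq:sde} with field $h$ and $Y_0=X^{h+\delta+k}_0$. By
\eqref{eq:drop},
\[
 X^h_T\leq Y_T\leq X^{h+\delta+k}_T-k/2.
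\]
Under $\pi_h$ and $\pi_{h+\delta+k}$, the mean of $f_Q$ lies in $[0,CW^2]$. By
\eqref{eq:subgaussian}, truncating $f_Q$ at $\pm W^3$ therefore changes
$\E[f_Q(Y_T)-f_Q(X^h_T)]$ by at most $e^{-W}$. So \eqref{eq:warm} bounds this
expectation by $3W^4\eta^{1/8}$. Summing over the cells of $\Omega$ gives
$\E\int_\Omega(Y_T-X^h_T)\leq CW^7\eta^{1/8}$. Lemma~\ref{lem:coupling} also
gives $\E\int_\Omega(Y_T-X^h_T)^3\leq CW^9$. Since $X^{h+k}\geq X^h$,
\[
 \E\int_\Omega(Y_T-X^{h+k}_T)_+^2\leq\E\int_\Omega(Y_T-X^h_T)^2
 \leq CW^8\eta^{1/16}\leq W^{-11}.
\]

Outside $\Omega$, we use $Y_T-X^{h+k}_T\leq D-k/2$ with
$D=X^{h+\delta+k}_T-X^{h+k}_T$. Here $\E D\leq1$ and
$k(x)/2-1\geq(W+\abs{x})/32$, so \eqref{eq:fluctuation} applies. Altogether,
$\E\norm{(Y_T-X^{h+k}_T)_+}^2\leq W^{-10}$. The claim follows from
\eqref{eq:almost-ordered} and \eqref{eq:supersolution}.
\end{proof}

\begin{proposition}
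\label{prop:descent}
Let $S=W^5T$. If $\rho$ is a probability measure with
$\rho\leq\exp(e^{3W})\,\pi$, then $\rho P_S\preceq_{1/20}\pi_{k_z}$ for every
$z\in\Lambda$.
\end{proposition}

\begin{proof}
By translation invariance, take $z=0$. We proceed in three stages.

First we dominate $\rho$ by a large field. By the Otto--Villani theorem
\cite{OV00}, $\mathrm{LS}(A)$ bounds the squared Wasserstein distance to $\pi$
by $2A$ times the relative entropy. Since $A\leq e^W$, we can couple
$Y_0\sim\rho$ and $X_0\sim\pi$ so that $\E\norm{Y_0-X_0}^2\leq2e^{4W}$. Evolve
both with field zero and the same noise. Then
$\norm{Y_s-X_s}\leq e^{s/10}\norm{Y_0-X_0}$, and
$\abs{m(Y_s)-m(X_s)}\leq\norm{G_1}\norm{Y_s-X_s}$ pointwise. With probability at
least $1-2e^{-2W}$ we have $\norm{Y_0-X_0}\leq e^{3W}$. On this event, Duhamel's
formula gives
\[
 Y_{4W}-X_{4W}\leq e^{-4W}(Y_0-X_0)+H_0,\qquad H_0=e^{4W}.
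\]
By Lemma~\ref{lem:coupling}, $\pi_{H_0+k}$ dominates the law of $X_{4W}+H_0$.
Thus \eqref{eq:almost-ordered} and \eqref{eq:supersolution} give
$\rho P_{4W+1}\preceq_{2e^{-W}}\pi_{H_0+k}$.

Next we lower the field geometrically. For $H\geq W$, let
$H'=\max\{W,(1-\frac1{16\chi})H\}$. Let $Y$ solve \eqref{eq:sde} with field zero
and $Y_0=X^{H+k}_0$. The difference $D=X^{H+k}_1-X^{H'+k}_1$ has mean at most
$H/4$, so \eqref{eq:drop} gives
\[
 Y_1-X^{H'+k}_1\leq D-\E D-(H+k)/4.
\]
Since $(H+k(x))/4\geq(W+\abs{x})/32$, estimates \eqref{eq:fluctuation} and
\eqref{eq:almost-ordered} show that
$\pi_{H+k}P_2\preceq_{W^{-5}}\pi_{H'+k}$. At most $W^2$ such steps lead from
$H_0$ to $W$.

Finally, apply Lemma~\ref{lem:lowering} with $h=W-\delta,W-2\delta,\dots,0$. By
\eqref{eq:supersolution}, its conclusion also holds with $P$ in place of $P^h$.
These $W^4$ steps lead from $\pi_{W+k}$ to $\pi_k$. The total error is at most
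$2e^{-W}+W^{-3}+W^{-1}\leq1/20$. The total time is less than $S$, and
\eqref{eq:supersolution} covers the remaining time.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:main}}

Proposition~\ref{prop:descent} has only constant accuracy, but it covers initial
laws of exponentially large entropy. We first improve the accuracy. We then
combine the result with the exponential bound \eqref{eq:A} to control rare
events.

\paragraph{Improving the accuracy.}
Put $q=e^{W/2}$. All $L^p$ norms below refer to $\pi$. We claim that, for every
cell $Q$,
\begin{equation}
\label{eq:Lq}
 \norm{P_sf_Q}_q\leq e^{-\sqrt W}\qquad(s\geq WS).
\end{equation}
For $0\leq j\leq W$, let $F_j=P_{jS}f_Q$ and $E_j=4^{W-j}e^W$. Each $F_j$ is odd
and increasing. We show by induction that
\begin{equation}
\label{eq:quantile}
 \pi(\abs{F_j}>r_j)\leq e^{-E_j},\qquad\text{where}\quad
 r_0=C\sqrt{\chi E_0},\quad r_{j+1}=\frac{r_j}{10}+2e^{-2\sqrt W}.
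\end{equation}
The case $j=0$ follows from \eqref{eq:subgaussian}. Suppose that
\eqref{eq:quantile} holds for $j$ but fails for $j+1$. Let $\rho$ be $\pi$
conditioned on $\{F_{j+1}>r_{j+1}\}$. By symmetry,
$\rho\leq2e^{E_{j+1}}\pi\leq\exp(e^{3W})\pi$, and $\rho P_S$ obeys the same
bound. Let $\bar F_j$ be the truncation of $F_j$ at $\pm r_j$. By the
Cauchy--Schwarz inequality,
\[
 \rho P_S(F_j-\bar F_j)\leq2e^{E_{j+1}}\norm{f_Q}_2\,e^{-E_j/2}\leq e^{-W}.
\]
Fix $z\in Q$. Proposition~\ref{prop:descent} gives
$\rho P_S(\bar F_j)\leq\pi_{k_z}(\bar F_j)+r_j/10$. The function $F_j-\bar F_j$
is odd and increasing, so its mean under $\pi_{k_z}$ is nonnegative. By
\eqref{eq:supersolution} and \eqref{eq:wall},
\[
 \pi_{k_z}(\bar F_j)\leq\pi_{k_z}(F_j)\leq\pi_{k_z}(f_Q)\leq e^{-2\sqrt W}.
\]
Hence $\rho(F_{j+1})=\rho P_S(F_j)\leq r_{j+1}$, which contradicts the
definition of $\rho$. This proves \eqref{eq:quantile}. Since
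$r_W\leq4e^{-2\sqrt W}$, H\"older's inequality gives
\[
 \norm{F_W}_q\leq r_W+\norm{f_Q}_{2q}\,e^{-E_W/(2q)}
 \leq4e^{-2\sqrt W}+C\sqrt{\chi q}\,e^{-q/2}\leq e^{-\sqrt W}.
\]
The semigroup is a contraction on $L^q$, so \eqref{eq:Lq} follows.

\paragraph{The linear response.}
Let $R=2WS+2$ and
\[
 \Xi_s(y)=\sum_Q\nabla_yP_sf_Q=\E\int J_s(x,y)\dd{x}.
\]
This is a function of the initial configuration, with
$0\leq\Xi_s\leq e^{s/10}$. Differentiating the backward equation gives
$\partial_s\Xi_s=(\mathcal L^0-1+\Sigma)\Xi_s$. Hence
\[
 \Xi_R(y)\leq e^{-R}+\int_0^Re^{-(R-s)}P_{R-s}\bigl[(G_1*\Xi_s)(y)\bigr]\dd{s}.
\]
The times $s\leq R/2$ contribute at most $Ce^{-R/3}$. For $s\geq R/2$, split the
sum over $Q$. By \eqref{eq:jacobian} and the weighted bounds on $G_1$ and
$\bar J_s$, the cells at distance more than $CR$ from $y$ contribute at most
$e^{-R}$ in total. For each of the other $O(R^d)$ cells, \eqref{eq:smoothing}
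gives
\[
 (G_1*\nabla P_sf_Q)(y)\leq\norm{G_1}\norm{\nabla P_sf_Q}
 \leq C\bigl(P_1[(P_{s-1}f_Q)^2]\bigr)^{1/2}.
\]
By \eqref{eq:Lq}, the right side has $L^q$ norm at most $Ce^{-\sqrt W}$. Since
$R\leq3W^{706}$, we conclude that
\begin{equation}
\label{eq:response}
 \norm{\Xi_R(y)}_q\leq CR^de^{-\sqrt W}+Ce^{-R/3}\leq\frac1{16}.
\end{equation}

\paragraph{Contraction of gradients.}
For smooth $F$ with bounded gradient, let
$\mathcal N(F)=\max_x\norm{\nabla_xF}_{2R}$. H\"older's inequality in
\eqref{eq:jacobian} gives
\[
 \abs{\nabla_yP_RF}\leq\Xi_R(y)^{1-1/R}
 \Bigl(\int\bar J_R(x-y)\,P_R\bigl(\abs{\nabla_xF}^R\bigr)\dd{x}\Bigr)^{1/R}.
\]
By \eqref{eq:response}, the first factor has $L^q$ norm at most $1/4$. By
$\mathrm{LS}(A)$ and Gross's theorem \cite[Theorem~5.2.3]{BGL14}, $P_R$ is a
contraction from $L^2$ to $L^{2+1/A}$. Since $\int\bar J_R\leq e^{R/10}$, the
second factor has $L^{R(2+1/A)}$ norm at most $e^{1/10}\mathcal N(F)$. By
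\eqref{eq:A} and $W\geq\chi^2$,
\[
 \frac1{2R}-\frac1{R(2+1/A)}=\frac1{2R(2A+1)}\geq\frac1q.
\]
A second use of H\"older's inequality gives
$\mathcal N(P_RF)\leq\mathcal N(F)/2$. Consequently,
\[
 \Var_\pi(P_{nR}F)\leq AL^d\,\mathcal N(F)^2\,4^{-n}\qquad(n\geq1).
\]
By the spectral theorem, the spectral measure of $F-\pi(F)$ for $-\mathcal L^0$
is supported in $[(\log2)/R,\infty)$. Such functions $F$ are dense in
$L^2(\pi)$. Hence
\begin{equation}
\label{eq:poincare-pi}
 \Var_\pi(F)\leq2R\,\pi\bigl(\norm{\nabla F}^2\bigr).
\end{equation}

\paragraph{Return to the original measure.}
Let $\varphi\sim\nu$ and $Y=\varphi+\zeta$. Given $Y$, the law of $\varphi$ is
$\nu_{1,Y}$. For a smooth function $F$ of $\varphi$, put
$\widetilde F(Y)=\nu_{1,Y}(F)$. By \eqref{eq:dss},
\[
 \norm{\nabla\widetilde F}^2=\norm{\Cov_{\nu_{1,Y}}(F,\varphi)}^2
 \leq\chi_1\Var_{\nu_{1,Y}}(F).
\]
Using \eqref{eq:poincare-pi} and then Lemma~\ref{lem:lsi}, we obtain
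\begin{align*}
 \Var_\nu(F)&=\E\Var_{\nu_{1,Y}}(F)+\Var_\pi(\widetilde F)\\
 &\leq(1+3R)\,\E\Var_{\nu_{1,Y}}(F)
 \leq e(1+3R)\,\nu\bigl(\norm{\nabla F}^2\bigr).
\end{align*}
Since $R\leq3W^{706}$ and $W=\lceil\chi^{b_0}\rceil$, the last constant is at
most $\chi^b$ for a sufficiently large absolute $b$. This proves
Theorem~\ref{thm:main}.\hfill$\square$

\end{document}
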